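\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\ind}{\mathbf 1}
\newcommand{\gap}{\mathfrak g}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\begin{document}
\title[Collapse of the self-attracting walk]{Sharp collapse transition and critical coexistence for the self-attracting random walk}
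\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the continuous-time simple random walk on $\Z^d$, $d\ge2$, weighted by $\exp(\beta J_T/T)$, where $J_T$ is its self-intersection local time. Brydges and Slade found a diffusive phase for small $\beta$, and Bolthausen and Schmock proved collapse above a variational threshold $\beta_c$. We prove that the walk is diffusive for every $\beta<\beta_c$ and that the transition is of first order. For $d\ge3$ we also settle the critical point. There the two phases coexist: the path measure is asymptotically a mixture of the free walk and of a positive recurrent walk bound to a lattice soliton, and both weights are positive and explicit. We determine the weights throughout a window of width $1/T$, and we identify the collapsed limit for every $\beta>\beta_c$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

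\section{Introduction}

A long chain molecule whose segments attract one another may stay an open coil, or it may fold into a small globule. Random walks reweighted by their self-intersections are the standard models of this change of state. If each coincidence earns a fixed reward, a folded path gains an amount quadratic in its length, and entropy cannot compete. A true competition appears when the reward is inversely proportional to the length. The same scaling occurs in the mean-field approximation of the polaron~\cite{DV83,BKM17}.

Let $X$ be the walk on $\Z^d$ that starts at the origin and jumps along each edge at rate one. Its law is $\PP$ and its generator is $\Delta\psi(x)=\sum_{y\sim x}(\psi(y)-\psi(x))$. The local time, the empirical measure and the self-intersection local time are
\[
\ell_T(x):=\int_0^T\ind_{\{X_t=x\}}\,dt,\qquad L_T:=\ell_T/T,\qquad J_T:=\norm{\ell_T}_2^2 .
\]

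\begin{defn}[The model]
For $\beta>0$, the self-attracting walk of length $T$ has law
\[
d\PP_{T,\beta}:=\frac{1}{Z_T(\beta)}\,e^{\beta J_T/T}\,d\PP,\qquad Z_T(\beta):=\E\,e^{\beta J_T/T}.
\]
\end{defn}

Two theorems from the 1990s describe the ends of the parameter range when $d\ge2$. Brydges and Slade~\cite{BrS95}, working in discrete time, proved that the walk is diffusive for sufficiently small $\beta$. Bolthausen and Schmock~\cite{BoS97} proved that it stays within a tight distance of the origin whenever the free energy is positive. To our knowledge it has remained undecided whether there is an intermediate phase, and what the walk does at the transition. We answer the first question for all $d\ge2$ and the second for all $d\ge3$.

\section{Main Results}

The results involve a variational problem and the fluctuations around its solution. We write $\cE(\psi):=\ip{\psi}{-\Delta\psi}$.

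\begin{defn}[Soliton]
Set $\cW_\beta(\psi):=\beta\norm{\psi}_4^4-\cE(\psi)$ and
\[
f(\beta):=\sup_{\norm{\psi}_2=1}\cW_\beta(\psi),\qquad
\beta_c:=\inf_{\norm{\psi}_2=1}\frac{\cE(\psi)}{\norm{\psi}_4^4}.
\]
A soliton is a nonnegative unit vector $\varphi$ with $\cW_\beta(\varphi)=f(\beta)$.
\end{defn}

Flat trial functions show that $f\ge0$, and $f(\beta)>0$ exactly when $\beta>\beta_c$. The number $2\beta_c$ is Weinstein's excitation threshold~\cite{W99} for the cubic discrete nonlinear Schr\"odinger equation (DNLS). A soliton is strictly positive and satisfies
\begin{equation}\label{eq:EL}
H\varphi=\lambda\varphi,\qquad H:=\Delta+V,\quad V:=2\beta\varphi^2,\quad \lambda:=f(\beta)+\beta\norm{\varphi}_4^4>0 .
\end{equation}

\begin{defn}[Bound walk and fluctuation operator]
Let $\widehat X$ be the chain that jumps from $x$ to a neighbor $y$ at rate $\varphi(y)/\varphi(x)$. Let $\Pi$ be the orthogonal projection onto $\varphi^\perp$. If $\lambda-H$ is bounded below by a positive constant on $\varphi^\perp$, define $\Sigma$ on $\ell^2(\Z^d)$ by
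\[
\ip{W}{\Sigma W}:=2\,\ip{\Pi(W\varphi)}{(\lambda-H)^{-1}\Pi(W\varphi)} .
\]
\end{defn}

\subsection{The diffusive phase}
Let $X^{(T)}_t:=X_{Tt}/\sqrt T$ for $t\in[0,1]$, and let $B$ be Brownian motion whose generator is the Laplacian. For $d\ge3$ let $G:=(-\Delta)^{-1}$ be the Green function. For $d=2$ let $q_\eta(y):=(4\pi\eta)^{-1}e^{-|y|^2/4\eta}$. The centered version $\gamma_\eta$ of $\iint_{[0,1]^2}q_\eta(B_s-B_t)\,ds\,dt$ converges in $L^2$, as $\eta\to0$, to the renormalized self-intersection local time $\gamma$; see~\cite{V69,C10}.

\begin{thm}[No intermediate phase]\label{thm:sharp}
Let $d\ge2$. Then $0<\beta_c\le2d$, and the following hold.
\begin{enumerate}[\upshape a)]
\item If $d\ge3$ and $\beta<\beta_c$, then $Z_T(\beta)\to e^{2\beta G(0)}$ and $\norm{\PP_{T,\beta}-\PP}_{\rm TV}\to0$.
\item If $d=2$ and $\beta<\beta_c$, then $Z_T(\beta)e^{-\beta\E J_T/T}\to\E e^{\beta\gamma}<\infty$. Under $\PP_{T,\beta}$, the path $X^{(T)}$ converges in law to $B$ reweighted by $e^{\beta\gamma}/\E e^{\beta\gamma}$.
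\item The free energy $f(\beta)=\lim T^{-1}\log Z_T(\beta)$ satisfies $f'(\beta_c+)>0=f'(\beta_c-)$.
\end{enumerate}
\end{thm}

\subsection{The soliton}
The critical point cannot be decided on the exponential scale. It requires exact information on the maximizers, down to $\beta_c$ itself.

\begin{thm}[Uniqueness and nondegeneracy]\label{thm:soliton}
Let $d\ge3$ and $\beta\ge\beta_c$. There is exactly one soliton $\varphi$ up to translation. When its maximum is placed at the origin, $\varphi(0)^2>0.87$, and $\varphi$ is even and decays exponentially. The operator $\Sigma$ is well defined and of trace class, and $2\beta\norm{\Sigma}\le0.9$.
\end{thm}

We may therefore define
\[
\mathcal K(\beta):=\norm{\varphi}_1^2\,\det(1-2\beta\Sigma)^{-1/2}\in(0,\infty).
\]

\subsection{The critical point and the collapsed phase}
Let $z_T$ be the site with the largest local time, with ties broken lexicographically. We say that a family of path laws \emph{collapses onto $\varphi$} if, as $T\to\infty$,
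\begin{enumerate}[\upshape i.]
\item $\norm{L_T-\varphi^2(\cdot-z_T)}_2\to0$ in probability, and there is $C$ such that $\max_{t\le T}|X_t|\le C\log T$ with probability tending to one;
\item for each $t_0$, the pair $\bigl((X_t-z_T)_{t\le t_0},\,X_T-z_T\bigr)$ converges in law to $\bigl((\widehat X_t)_{t\le t_0},\,y\bigr)$, where $y$ is independent of $\widehat X$, and both $\widehat X_0$ and $y$ have law $\varphi/\norm{\varphi}_1$.
\end{enumerate}

\begin{thm}[Coexistence]\label{thm:crit}
Let $d\ge3$, $s\in\R$ and $\beta_T=\beta_c+s/T$. Let $\varphi$ be the soliton at $\beta_c$, and let $\mathcal C_T:=\{L_T(z_T)>1/2\}$. Then
\[
Z_T(\beta_T)\to e^{2\beta_cG(0)}+\mathcal K(\beta_c)\,e^{s\norm{\varphi}_4^4},\qquad
\PP_{T,\beta_T}(\mathcal C_T)\to\pi(s):=\frac{\mathcal K(\beta_c)\,e^{s\norm{\varphi}_4^4}}{e^{2\beta_cG(0)}+\mathcal K(\beta_c)\,e^{s\norm{\varphi}_4^4}} .
\]
Conditioned on $\mathcal C_T$, the law $\PP_{T,\beta_T}$ collapses onto $\varphi$. Conditioned on the complement, its total variation distance to $\PP$ tends to zero.
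\end{thm}

In particular, at $\beta_c$ the rescaled path converges to Brownian motion with probability $1-\pi(0)$ and to the zero path with probability $\pi(0)$, where $0<\pi(0)<1$.

\begin{thm}[Collapsed phase]\label{thm:coll}
Let $d\ge3$ and $\beta>\beta_c$. Then $Z_T(\beta)e^{-Tf(\beta)}\to\mathcal K(\beta)$, and $\PP_{T,\beta}$ collapses onto the soliton at $\beta$.
\end{thm}

\begin{rem}
We do not prove Theorem~\ref{thm:soliton} for $d=2$, and the planar critical point remains open. See Section~\ref{sec:disc}.
\end{rem}

\section{Background, Literature Review and Heuristics}

\subsection{Self-attracting walks}
The limits in Theorem~\ref{thm:sharp} are those that Brydges and Slade~\cite{BrS95} obtained for small $\beta$. Bolthausen and Schmock~\cite{BoS97} treated finite-range attractions in continuous time. When $f(\beta)>0$ they proved uniform exponential moments for $|X_t|$, and they described subsequential limits as mixtures of ergodic walks. For the on-site attraction they proved convergence when $\beta$ is large, which is where they could show uniqueness of the maximizer. Bolthausen's lectures~\cite{B02} present both works. A first-order transition is known for the quenched charged polymer~\cite{HKW11}. For recent work on repulsive interactions see~\cite{SS26}.

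\subsection{Self-intersection local times}
Le Gall~\cite{LG94} proved that $\gamma$ has some exponential moments, and Bass and Chen~\cite{BC04} found the critical exponent. Moderate deviations for planar walks in discrete time are due to Bass, Chen and Rosen~\cite{BCR06}. For higher dimensions see~\cite{A09,Ca10,C10}. Theorem~\ref{thm:free} below is a uniform, continuous-time form of upper bounds of this kind. Its proof uses the dyadic decomposition, moment bounds and frequency splitting of these works. We include it because we need that form.

\subsection{Solitons and dispersion}
Our scheme comes from the work of Dey, Kirkpatrick and Krishnan~\cite{DKK22} on the focusing DNLS Gibbs measure, which builds on Chatterjee~\cite{Ch14}. They divide a conserved mass between a soliton, carried by a few sites whose position has negligible entropy, and a dispersed free field. They then optimize over the division, and in the dispersed phase they show that the nonlinear tilt is integrable.

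Here time is the conserved mass, and the free walk replaces the free field. A walk that spends a fraction $a$ of its time in the profile $\psi^2$, and diffuses otherwise, has weight roughly
\[
\exp\bigl(T\bigl[\beta a^2\norm{\psi}_4^4-a\,\cE(\psi)\bigr]\bigr).
\]
The exponent is convex in $a$, so only $a=0$ and $a=1$ matter. At $\beta_c$ both give exponent zero, and the prefactors decide the outcome. A degenerate soliton could make the second prefactor diverge. Continuation from the decoupled limit, as in~\cite{MA94}, excludes this for large $\beta$. Theorem~\ref{thm:soliton} reaches $\beta_c$ by means of a two-point capacity inequality.

Laplace asymptotics for Markov processes on compact spaces are classical~\cite{BDT95}, as are mixtures of competing maximizers in mean-field spin systems~\cite{EN78}. In our problem the state space is infinite, and one of the competitors is not a maximizer but a loss of compactness.

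\subsection{Notations}
A bar denotes centering, as in $\bar J_T=J_T-\E J_T$. The heat kernel of $X$ is $p_t$. Fourier integrals are over $[-\pi,\pi]^d$ with normalized measure, and $\varepsilon(k):=2\sum_i(1-\cos k_i)$. We put
\[
\chi_m(k):=(m+\varepsilon(k))^{-1},\qquad b(m):=\int\chi_m(k)^2\,dk .
\]
For $d\ge2$ we have $\sup_{m>0}m\,b(m)<\infty$. For $d\ge3$, dominated convergence gives $m\,b(m)\to0$ as $m\to0$. Constants $c,C$ do not depend on $T$. For small $\delta_1,\delta>0$ the diffusive and collapsed events are
\[
\cD:=\{\norm{L_T}_2^2\le\delta_1\},\qquad
\cN_z:=\{\norm{L_T-\varphi^2(\cdot-z)}_2\le\delta\},\qquad \cN:=\bigcup_z\cN_z .
\]

\subsection{Organization of the Paper}
Section~\ref{sec:free} controls the weight on $\cD$. Section~\ref{sec:soliton} studies the soliton. Section~\ref{sec:sep} shows that all other paths outside $\cN$ are negligible, and Section~\ref{sec:coll} computes the weight of $\cN$. The main theorems are assembled in Section~\ref{sec:proofs}, and Section~\ref{sec:disc} lists open questions.

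\section{Self-Intersections of the Free Walk}\label{sec:free}

Put $\beta_*:=5$ if $d=2$ and $\beta_*:=\infty$ if $d\ge3$. The trial function $\delta_0$ gives $\beta_c\le2d$, so $\beta_c<\beta_*$.

\begin{thm}\label{thm:free}
\begin{enumerate}[\upshape a)]
\item For each $\beta'\in(0,\beta_*)$ there is $\delta_1\in(0,1/4)$ such that $\sup_{T\ge1}\E[e^{\beta'\bar J_T/T};\cD]<\infty$.
\item If $d\ge3$, then $\bar J_T/T\to0$ in $L^2$. If $d=2$, then $(X^{(T)},\bar J_T/T)\to(B,\gamma)$ in law.
\end{enumerate}
\end{thm}

\subsection{Mutual intersections}
Let $w$ be an even kernel with $0\le\hat w\le1$, and let $X'$ be an independent copy of $X$. Define
\begin{gather*}
J_T[w]:=\iint_{[0,T]^2}w(X_s-X_{s'})\,ds\,ds',\qquad
M_t[w]:=\iint_{[0,t]^2}w(X_s-X'_{s'})\,ds\,ds',\\
\omega(w,m):=m\Bigl(\iint\chi_m(k)^2\,\hat w(k-k')^2\,\chi_m(k')^2\,dk\,dk'\Bigr)^{1/2}\le m\,b(m)\le C .
\end{gather*}

\begin{lem}\label{lem:mom}
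For even $n\ge2$ and $t\le T$ we have $\norm{M_t[w]}_{L^n}\le CnT\,\omega(w,n/T)^{1/2}$.
\end{lem}

\begin{proof}
By Parseval's identity,
\[
\E M_t[w]^n=\int\prod_{j}\hat w(k_j)\,\Bigl|\E\prod_{j}\hat\ell_t(k_j)\Bigr|^2dk_1\cdots dk_n .
\]
Order the $n$ time variables and use independence of increments. For every $m>0$ this gives
\[
0\le\E\prod_j\hat\ell_t(k_j)\le e^{mt}\sum_{\sigma\in S_n}\prod_j\chi_m(k_{\sigma(j)}+\dots+k_{\sigma(n)}).
\]
Apply the Cauchy--Schwarz inequality to the sum over $\sigma$, take the partial sums as new variables, and bound the last factor $\hat w$ by one. We obtain
\[
\E M_t[w]^n\le(n!)^2e^{2mt}\ip{\chi_m}{K^{n-1}\chi_m},
\]
where $K$ has kernel $\chi_m(k)\hat w(k-k')\chi_m(k')$. The Hilbert--Schmidt norm of $K$ is $\omega/m$, with $\omega=\omega(w,m)$. For $m=n/T$ the right side is at most $(e^2nT)^n\,m\,b(m)\,\omega^{n-1}\le(CnT)^n\omega^{n/2}$.
\end{proof}

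The quantity $\omega$ is small in two situations:
\begin{equation}\label{eq:omega}
\begin{aligned}
&d\ge3:&&\omega(\delta_0,m)\to0&&\text{as }m\to0,\\
&d=2:&&\omega(\delta_0-p_\tau,m)\to0&&\text{as }\tau m\to0 .
\end{aligned}
\end{equation}
The first is immediate. In the second, $\hat w\le\min(1,\tau\varepsilon)$, and rescaling gives
\[
\omega^2\le C\iint_{\R^2\times\R^2}\frac{\min(1,\tau m|k-k'|^2)^2}{(1+|k|^2)^2(1+|k'|^2)^2}\,dk\,dk' .
\]

\begin{lem}\label{lem:dyadic}
For each integer $j_0\ge0$ we can write $\bar J_T[w]/T=R+R'$ with $\E R=0$ and
\[
\log\E e^{\theta R}\le C2^{-j_0}\theta^2\quad(|\theta|\le c2^{j_0}),\qquad
\norm{R'}_{L^n}\le C2^{j_0}n\,\omega(w,n/T)^{1/2}\quad(n\text{ even}).
\]
The constants do not depend on $w$ or $j_0$.
\end{lem}

\begin{proof}
Divide $[0,T]$ into $2^{j-1}$ equal intervals. Let $M_{j,i}$ be the integral of $w(X_s-X_{s'})$ with $s$ in the left half and $s'$ in the right half of the $i$th interval. Then $J_T[w]=2\sum_{j\ge1}\sum_iM_{j,i}$, and the series converges absolutely. For fixed $j$ the $M_{j,i}$ are independent. By time reversal at the midpoint, each has the law of $M_{T2^{-j}}[w]$.

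Let $R'$ collect the centered terms with $j\le j_0$, and $R$ the others. Lemma~\ref{lem:mom} gives the bound on $R'$. It also gives $\norm{M_t[w]}_{L^n}\le Cnt$, and hence
\[
\log\E e^{\theta\bar M_{j,i}/T}\le C\theta^24^{-j}\qquad\text{for }|\theta|\le c2^j .
\]
Now apply H\"older's inequality to the levels $j>j_0$, with weights $a_j$ proportional to $2^{-(j-j_0)/4}$ and summing to one. For $|\theta|\le c2^{j_0}$ we get $\log\E e^{\theta R}\le C\theta^2\sum_{j>j_0}2^{-j}/a_j\le C2^{-j_0}\theta^2$.
\end{proof}

\subsection{Low frequencies in the plane}

\begin{lem}\label{lem:low}
Let $d=2$. If $\tau\to\infty$ and $T/\tau\to\infty$, then $\log\E e^{5J_T[p_\tau]/T}=o(T/\tau)$.
\end{lem}

\begin{proof}
Fix $s>0$, and cut $[0,T]$ into $k=\lceil T/(s\tau)\rceil$ intervals of length $t=T/k$. The kernel $p_\tau$ is positive definite. By convexity, $J_T[p_\tau]/T$ is therefore at most a sum of $k$ independent copies of $J_t[p_\tau]/t$. This variable is bounded by $Cs$. The local central limit theorem and the invariance principle give
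\[
\E e^{5J_t[p_\tau]/t}\to\Psi(s):=\E\exp\Bigl(\frac5s\iint_{[0,s]^2}q_1(B_u-B_{u'})\,du\,du'\Bigr).
\]
It remains to prove that $\log\Psi(s)=o(s)$. The Donsker--Varadhan formula~\cite{DV83}, valid for any continuous pair potential vanishing at infinity~\cite{MV16}, states that
\[
\lim_{s\to\infty}\frac1s\log\Psi(s)=\sup\bigl\{5\ip{\psi^2}{q_1*\psi^2}-\norm{\nabla\psi}_2^2:\psi\in H^1(\R^2),\ \norm{\psi}_2=1\bigr\}.
\]
Beckner's sharp Hausdorff--Young inequality~\cite{Be75} on $\R^2$, followed by H\"older's inequality, gives for unit $\psi$ and $m>0$
\[
\norm{\psi}_4^4\le\frac{16}{27}\Bigl(\int_{\R^2}|\hat\psi|^{4/3}\frac{dk}{(2\pi)^2}\Bigr)^3\le\frac{16}{27}\cdot\frac{(\norm{\nabla\psi}_2^2+m)^2}{4\pi m}.
\]
Take $m=\norm{\nabla\psi}_2^2$. Then $\ip{\psi^2}{q_1*\psi^2}\le\norm{\psi}_4^4\le\frac{16}{27\pi}\norm{\nabla\psi}_2^2$. As $\frac{16}{27\pi}<\frac15$, the supremum is zero.
\end{proof}

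\begin{proof}[Proof of Theorem~\ref{thm:free}]
We first show that if $h\to\infty$ and $h/T\to0$, then
\begin{equation}\label{eq:md}
\limsup h^{-1}\log\PP(\bar J_T\ge hT)\le-\beta_* .
\end{equation}
Fix $K>5$ and $\epsilon\in(0,1/4)$, and choose $j_0$ with $c2^{j_0}\ge K/\epsilon$. Take $w=\delta_0$ if $d\ge3$. Take $w=\delta_0-p_\tau$ with $\tau=\eta T/h$ if $d=2$. In Lemma~\ref{lem:dyadic} we then have $\PP(R\ge\epsilon h)\le C_{K,\epsilon}e^{-Kh}$.

Let $n$ be the least even integer above $Kh$. By~\eqref{eq:omega}, eventually $\norm{R'}_{L^n}\le\epsilon h/e$, provided in the planar case that $\eta$ is small in terms of $K$ and $\epsilon$. Markov's inequality gives $\PP(R'\ge\epsilon h)\le e^{-Kh}$. Since $K$ is arbitrary, this proves~\eqref{eq:md} for $d\ge3$. For $d=2$ we have $\bar J_T\le\bar J_T[w]+J_T[p_\tau]$, and Lemma~\ref{lem:low} gives
\[
\PP\bigl(J_T[p_\tau]\ge(1-2\epsilon)hT\bigr)\le e^{-5(1-2\epsilon)h+o(h)} .
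\]
Letting $\epsilon\to0$ proves~\eqref{eq:md}.

Fix $\beta''\in(\beta',\beta_*)$. There are $h_0$ and $\delta_1$ such that $\PP(\bar J_T\ge hT)\le e^{-\beta''h}$ whenever $h_0\le h\le\delta_1T$, because otherwise a sequence of counterexamples would contradict~\eqref{eq:md}. On $\cD$ we have $\bar J_T/T\le\delta_1T$. Integrating the tail gives a).

For b), Lemma~\ref{lem:dyadic} yields $\norm{\bar J_T[w]/T}_{L^2}\le C2^{-j_0/2}+C2^{j_0}\omega(w,2/T)^{1/2}$. By~\eqref{eq:omega} this settles $d\ge3$. For $d=2$ it shows that $\bar J_T[\delta_0-p_{\eta T}]/T\to0$ in $L^2$ as $\eta\to0$, uniformly in $T$. For fixed $\eta$, the local central limit theorem and the invariance principle give $(X^{(T)},\bar J_T[p_{\eta T}]/T)\to(B,\gamma_\eta)$ in law. Now let $\eta\to0$.
\end{proof}

\section{Soliton Solutions}\label{sec:soliton}

The Hausdorff--Young and H\"older inequalities give $\norm{\psi}_4^4\le(\cE(\psi)+m)^2b(m)$ for unit $\psi$. Taking $m=\cE(\psi)$, we get
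\begin{equation}\label{eq:GN}
\norm{\psi}_4^4\le4\,\cE(\psi)^2\,b(\cE(\psi)).
\end{equation}
In particular $\beta_c>0$ for $d\ge2$. In the rest of this section $d\ge3$, $\beta\ge\beta_c$ and $D:=2d$.

\subsection{Existence and compactness}

\begin{lem}\label{lem:compact}
Let $\psi_n\ge0$ be unit vectors with $\cW_\beta(\psi_n)\to f(\beta)$ and $\inf_n\norm{\psi_n}_4>0$. After translations, a subsequence converges in $\ell^2$ to a soliton. Such sequences exist.
\end{lem}

\begin{proof}
Since $\norm{\psi_n}_\infty^2\ge\norm{\psi_n}_4^4$, we may translate and extract so that $\psi_n\to\psi\ne0$ pointwise. Any function $\zeta$ with $\norm{\zeta}_2^2=a\in(0,1]$ satisfies
\[
\cW_\beta(\zeta)=a\,\cW_\beta(\zeta/\sqrt a)-\beta(a^{-1}-1)\norm{\zeta}_4^4\le af(\beta)-\beta(a^{-1}-1)\norm{\zeta}_4^4 .
\]
By the Brezis--Lieb lemma~\cite{BL83}, $\cW_\beta(\psi_n)=\cW_\beta(\psi)+\cW_\beta(\psi_n-\psi)+o(1)$. With $a=\norm{\psi}_2^2$ it follows that $f(\beta)\le f(\beta)-\beta(a^{-1}-1)\norm{\psi}_4^4$. Thus $a=1$, and the convergence is strong.

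If $\beta>\beta_c$, every nonnegative maximizing sequence eventually meets the hypothesis, because $f(\beta)>0$. If $\beta=\beta_c$, take a nonnegative minimizing sequence for the ratio defining $\beta_c$. By~\eqref{eq:GN} and $m\,b(m)\to0$, its energy stays away from zero, and hence so does its $\ell^4$ norm.
\end{proof}

\subsection{Localization}
Let $\varphi$ be any soliton, translated so that its maximum is at the origin. A prime denotes restriction to $\Z^d\setminus\{0\}$. Set
\[
a:=\varphi(0)^2,\quad u:=\varphi/\varphi(0),\quad t:=\norm{u'}_2^2=a^{-1}-1,\quad \kappa:=2\beta a,\quad\mu:=\lambda+D,\quad r:=\lambda/D .
\]
We use the classical values of $U_d:=DG(0)$, namely $U_3<1.5164$ and $U_4<1.24$; see~\cite{Wa39,Mo56}. The sequence $U_d$ is nonincreasing, by Jensen's inequality in the formula
\[
U_d=\int_0^\infty\Bigl(\int_{-\pi}^{\pi}e^{-s(1-\cos k)/d}\,\frac{dk}{2\pi}\Bigr)^dds .
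\]

\begin{lem}\label{lem:start}
If $\beta=\beta_c$, then $a>0.64$ and $r\ge0.42$.
\end{lem}

\begin{proof}
For $d=3$, consider the function equal to $1$ at the origin, $1/10$ at its neighbors, and zero elsewhere. Normalizing it gives $\beta_c\le1.06\cdot0.86\,D$. For $d\ge4$ use $\beta_c\le D$. In both cases $\beta_cG(0)\le1.383$. For $y\ne0$, the ratio $G(y)/G(0)$ is at most the return probability $1-1/U_d$, which is less than $\varrho:=0.341$.

Let $y\ne0$ carry the largest value of $u'$, and write $\rho:=u(y)\le1$. Then $\norm{\varphi}_4^4\le a(a+\rho^2(1-a))$. Since $f(\beta_c)=0$, we have $\lambda=\cE(\varphi)=\beta_c\norm{\varphi}_4^4$. For $\theta\ge0$, apply the inequality $\ip{\zeta}{\varphi}^2\le\ip{\zeta}{G\zeta}\,\cE(\varphi)$ to $\zeta=\delta_0+\theta\delta_y$. It gives
\begin{equation}\label{eq:cap}
\frac{(1+\theta\rho)^2}{1+2\varrho\theta+\theta^2}\le\frac{G(0)\lambda}{a}\le1.383\,\bigl(a+\rho^2(1-a)\bigr).
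\end{equation}
Suppose that $a\le0.64$. The right side is then at most $0.8852+0.498\rho^2$. If $\rho\le\varrho$, this is less than one, which contradicts~\eqref{eq:cap} at $\theta=0$. If $\rho>\varrho$, take $\theta=(\rho-\varrho)/(1-\rho\varrho)$. The left side becomes $(1-2\varrho\rho+\rho^2)/(1-\varrho^2)$, and~\eqref{eq:cap} implies
\[
0.246-0.772\rho+0.633\rho^2\le0 .
\]
This quadratic has negative discriminant, a contradiction. So $a>0.64$. Finally,~\eqref{eq:cap} at $\theta=0$ gives $r\ge a/U_d\ge0.42$.
\end{proof}

\begin{lem}\label{lem:local}
For every $\beta\ge\beta_c$ we have $t<0.14$, $\norm{u'}_\infty<0.15$ and $r\ge0.66$.
\end{lem}

\begin{proof}
Assume for now that $a>0.64$ and $r\ge0.42$. We derive three inequalities and apply them twice.

Let $G_\lambda:=(\lambda-\Delta)^{-1}$ and $g:=G_\lambda/G_\lambda(0)$. By~\eqref{eq:EL}, $u=\kappa\,G_\lambda*u^3$. Evaluation at the origin shows that $\kappa G_\lambda(0)\le1$. Therefore $u\le g*u^3$, and Young's inequality gives
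\begin{equation}\label{eq:young}
\norm{u'}_p\le\norm{g'}_p+\norm{g}_p\norm{u'}_3^3,\qquad p=2,3,\infty .
\end{equation}

Next we estimate $g'$. Let $A$ be the adjacency operator of $\Z^d\setminus\{0\}$, and let $e$ be the indicator of the neighbors of the origin. Then $g'=(\mu-A)^{-1}e$. The odd moments $\ip{e}{A^je}$ vanish by parity. Moreover, $\norm{e}_2^2=D$, $\norm{A}\le D$, and $\norm{Ae}_2^2=D(2D-3)\le D^3/4$ because $D\ge6$. Expanding in powers of $A$ yields, for $k=1,2$,
\[
\ip{e}{(\mu-A)^{-k}e}\le D^{1-k}F_k(r),\qquad
F_k(r):=\frac{3}{4(1+r)^k}+\frac1{8r^k}+\frac1{8(2+r)^k}.
\]
By the maximum principle and symmetry, $\norm{g'}_\infty=\ip{e}{g'}/D$. Hence
\begin{equation}\label{eq:g}
\norm{g'}_\infty\le F_1(r)/6,\qquad\norm{g'}_2^2\le F_2(r)/6,\qquad\norm{g'}_3^3\le F_1(r)F_2(r)/36 .
\end{equation}

Finally, \eqref{eq:EL} at the origin reads $\kappa=\mu-\ip{e}{u'}$. Thus $\mu-\sqrt{Dt}\le\kappa\le\mu$. Since also $\lambda\ge\beta a^2=\kappa/(2(1+t))$, we obtain
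\begin{equation}\label{eq:virial}
r\ge\frac{1-\sqrt{t/6}}{1+2t}.
\end{equation}

Each row of the table below starts from a lower bound on $r$. The next three entries follow from~\eqref{eq:g}, and they imply $\norm{g}_3<1.01$. So $x=\norm{u'}_3$ satisfies $x\le\norm{g'}_3+1.01x^3$, and also $x\le\sqrt t<0.75$. The first inequality fails both at $0.75$ and at the value in the fifth column. By convexity it fails between them, which gives the fifth entry. The last two entries follow from~\eqref{eq:young} with $p=2$ and from~\eqref{eq:virial}.
\begin{center}
\begin{tabular}{ccccccc}
\toprule
$r\ge$&$\norm{g'}_\infty\le$&$\norm{g'}_2^2\le$&$\norm{g'}_3\le$&$\norm{u'}_3\le$&$t\le$&new $r\ge$\\
\midrule
$0.42$&$0.1463$&$0.1837$&$0.300$&$0.340$&$0.2230$&$0.55$\\
$0.55$&$0.1267$&$0.1242$&$0.251$&$0.272$&$0.1398$&$0.66$\\
\bottomrule
\end{tabular}
\end{center}
The second row and~\eqref{eq:young} also give $\norm{u'}_\infty\le0.1267+0.272^3<0.15$.

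By Lemma~\ref{lem:start}, this proves the claim at $\beta_c$. Let $\beta>\beta_c$, and let $\varphi_c$ be a soliton at $\beta_c$. Adding the two maximality inequalities for $\varphi$ and $\varphi_c$ shows that $\norm{\varphi}_4\ge\norm{\varphi_c}_4$. Hence $a\ge\norm{\varphi_c}_4^4\ge1.14^{-2}>0.64$ and $\lambda\ge\beta_c\norm{\varphi_c}_4^4\ge0.42D$. The initial assumption therefore holds at $\beta$ as well.
\end{proof}

\subsection{Stability}
Consider the convex set
\[
\mathcal U:=\{v\in\ell^2:v(0)=1,\ \norm{v'}_2^2<0.14,\ \norm{v'}_\infty<0.15\}.
\]
By Lemma~\ref{lem:local} it contains $u$. Off the origin we have $V=\kappa u^2\le0.0225\mu$, whereas $\lambda\ge\frac{0.66}{1.66}\mu$. Since $-\Delta\ge0$, it follows that
\begin{equation}\label{eq:dir}
\ip{\zeta}{(\lambda-H)\zeta}\ge0.375\,\mu\norm{\zeta}_2^2\qquad\text{whenever }\zeta(0)=0 .
\end{equation}

\begin{lem}\label{lem:stable}
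If $v\in\mathcal U$ and $\psi=v/\norm{v}_2$, then $\beta\norm{\psi^2-\varphi^2}_2^2\le0.9\,\ip{\psi}{(\lambda-H)\psi}$.
\end{lem}

\begin{proof}
The function $\psi(0)(v-u)$ vanishes at the origin and differs from $\psi$ by a multiple of $\varphi$. By~\eqref{eq:dir} and $\psi(0)^2>1/1.14$,
\[
\ip{\psi}{(\lambda-H)\psi}\ge0.328\,\mu\norm{v-u}_2^2 .
\]
Put $\alpha:=\norm{v}_2^{-2}$. The derivative of the map $v\mapsto\alpha v^2$, in a direction $\zeta$ with $\zeta(0)=0$, is $2\alpha v(\zeta-\alpha\ip{v}{\zeta}v)$. Its square at the origin is at most
\[
\frac{4\norm{v'}_2^2}{(1+\norm{v'}_2^2)^4}\norm{\zeta}_2^2\le\frac{27}{64}\norm{\zeta}_2^2 .
\]
Its squared norm off the origin is at most $4\cdot0.15^2\norm{\zeta}_2^2$, because $\zeta\mapsto\zeta-\alpha\ip{v'}{\zeta}v'$ is a contraction. Integrating along the segment from $u$ to $v$ gives $\norm{\psi^2-\varphi^2}_2^2\le0.512\norm{v-u}_2^2$. Also $\beta=\kappa(1+t)/2\le0.57\mu$. The lemma follows from $0.57\cdot0.512<0.9\cdot0.328$.
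\end{proof}

\section{Separation of the Partition Function}\label{sec:sep}

We now isolate the few sites that carry a positive fraction of the time. Choosing them costs only a power of $T$, and the remaining sites contribute little to $J_T/T^2$. This is the counterpart of the separation argument in~\cite{DKK22}.

\begin{lem}\label{lem:sep}
Let $d\ge2$, and let $\mathcal A$ be a set of probability measures on $\Z^d$. Then
\[
\limsup_{T\to\infty}\frac1T\log\E\bigl[e^{\beta J_T/T};L_T\in\mathcal A\bigr]\le
\sup_{\nu\in\mathcal A}\ \sup_{\psi\ge0,\ \norm{\psi}_2=1}\bigl\{\cW_\beta(\psi)-\beta\norm{\psi^2-\nu}_2^2\bigr\}.
\]
\end{lem}

\begin{proof}
Leaving $\Lambda:=[-T^2,T^2]^d$ before time $T$ requires $T^2$ jumps. For large $T$ this has probability at most $e^{-T^2}$, while the weight is at most $e^{\beta T}$. We may therefore restrict to paths that stay in $\Lambda$.

Fix $\eta>0$, and round each value of $L_T$ down to a multiple of $\eta$. The result $\tilde\nu$ takes at most $(|\Lambda|+1)^{1/\eta}$ values, and $\norm{L_T-\tilde\nu}_2^2\le\eta$. Consequently
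\[
\beta J_T/T\le\ip{2\beta\tilde\nu}{\ell_T}-\beta T\norm{\tilde\nu}_2^2+\beta\eta T .
\]
For a fixed $\tilde\nu$, the Feynman--Kac formula bounds the restricted expectation of $e^{\ip{2\beta\tilde\nu}{\ell_T}}$ by $|\Lambda|^{1/2}e^{T\tilde\lambda}$. Here $\tilde\lambda$ is the top of the spectrum of $\Delta+2\beta\tilde\nu$. Completing the square gives
\[
\tilde\lambda-\beta\norm{\tilde\nu}_2^2=\sup_{\psi\ge0,\ \norm{\psi}_2=1}\bigl\{\cW_\beta(\psi)-\beta\norm{\psi^2-\tilde\nu}_2^2\bigr\}.
\]
Every relevant $\tilde\nu$ is within $\sqrt\eta$ of an element of $\mathcal A$. Sum over $\tilde\nu$, and let $T\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{cor}\label{cor:sep}
Fix $\delta_1,\delta>0$. There is $c>0$ such that the following hold for large $T$.
\begin{enumerate}[\upshape a)]
\item If $d\ge2$ and $\beta<\beta_c$, then $\E[e^{\beta J_T/T};\cD^c]\le e^{-cT}$.
\item If $d\ge3$ and $\beta\ge\beta_c$, then $\E[e^{\beta J_T/T};(\cD\cup\cN)^c]\le e^{(f(\beta)-c)T}$.
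\end{enumerate}
\end{cor}

\begin{proof}
If the supremum in Lemma~\ref{lem:sep} equals $f(\beta)$, there are $\nu_n\in\mathcal A$ and $\psi_n$ with $\cW_\beta(\psi_n)\to f(\beta)$ and $\norm{\psi_n^2-\nu_n}_2\to0$. In both cases $\norm{\nu_n}_2^2>\delta_1$, so $\liminf\norm{\psi_n}_4^4\ge\delta_1$. In case a) this contradicts $\cW_\beta(\psi_n)\le-(\beta_c-\beta)\norm{\psi_n}_4^4$. In case b), Lemma~\ref{lem:compact} and Theorem~\ref{thm:soliton} show that a subsequence of $\nu_n$ approaches the translates of $\varphi^2$. This contradicts the definition of $\cN^c$.
\end{proof}

The proof of Theorem~\ref{thm:soliton}, given in Section~\ref{sec:proofs}, uses only Section~\ref{sec:soliton}.

\section{The Collapsed Contribution}\label{sec:coll}

Let $d\ge3$ and $\beta\ge\beta_c$, and let $\gap>0$ be a lower bound for $\lambda-H$ on $\varphi^\perp$. This section proves the following statement.

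\begin{prop}\label{prop:coll}
Let $\beta_T=\beta+s/T$. For all small $\delta>0$,
\[
e^{-Tf(\beta)}\,\E\bigl[e^{\beta_TJ_T/T};\cN\bigr]\to\mathcal K(\beta)\,e^{s\norm{\varphi}_4^4},
\]
and $\PP_{T,\beta_T}(\cdot\mid\cN)$ collapses onto $\varphi$.
\end{prop}

Take $\delta\le0.1$. On $\cN_z$ we have $L_T(z)>1/2$, so $z_T=z$ and the events $\cN_z$ are disjoint. We translate $z$ to the origin, which turns the sum over $z$ into a sum over starting points. Define
\[
Y:=\ell_T-T\varphi^2,\qquad \Q_T[F]:=\sum_x\E_x\bigl[e^{\ip{V}{\ell_T}-\lambda T}F;\cN_0\bigr].
\]
Expanding $\norm{\ell_T}_2^2$ around $T\varphi^2$ and using~\eqref{eq:EL}, we find for bounded $F$
\begin{equation}\label{eq:tilt}
e^{-Tf(\beta)}\,\E\bigl[e^{\beta_TJ_T/T}F(X-z_T);\cN\bigr]=\Q_T\bigl[e^{\beta\norm{Y}_2^2/T+s\norm{L_T}_2^2}F(X)\bigr].
\end{equation}

\subsection{Uniform integrability}

\begin{lem}\label{lem:laplace}
There are $\epsilon,C>0$ such that every finitely supported $W$ with $\norm{W}_\infty\le\epsilon$ satisfies
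\[
\Q_T\bigl[e^{\ip{W}{Y}}\bigr]\le C\exp\Bigl(\frac{1.05\,T}{2}\ip{W}{\Sigma W}\Bigr).
\]
Moreover, $\Q_T(X_0=x,X_T=y)\le C\varphi(x)\varphi(y)$.
\end{lem}

\begin{proof}
Choose $\epsilon\le\lambda/4$ with $1-2\epsilon/\gap\ge1/1.05$. Let $\lambda_W$ be the top of the spectrum of $H+W$, and put $m_t:=(e^{t(H+W)}1)(0)$. Duhamel's formula reads
\[
e^{t(H+W)}1=e^{t(\Delta+W)}1+\int_0^te^{(t-t')(H+W)}\,V e^{t'(\Delta+W)}1\,dt' .
\]
Since $0\le e^{t(\Delta+W)}1\le e^{\epsilon t}$ and $\lambda_W\ge\lambda-\epsilon\ge\lambda/2+\epsilon$, it gives
\[
m_t\le e^{\epsilon t}+\norm{V}_2\int_0^te^{\lambda_W(t-t')+\epsilon t'}dt'\le Ce^{\lambda_Wt}.
\]
The indicator of $\cN_0$ is at most $2\ell_T(0)/T$. By the Markov property and the symmetry of the semigroup,
\[
\Q_T\bigl[e^{\ip{W}{Y}}\bigr]\le\frac2T\,e^{-T(\lambda+\ip{W}{\varphi^2})}\int_0^Tm_tm_{T-t}\,dt\le Ce^{T(\lambda_W-\lambda-\ip{W}{\varphi^2})}.
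\]
Write a unit vector as $\psi=\theta\varphi+\zeta$ with $\zeta\perp\varphi$. The potential $\widetilde W:=W-\ip{W}{\varphi^2}$ is bounded by $2\epsilon$, and $\ip{\varphi}{\widetilde W\varphi}=0$. Therefore
\[
\ip{\psi}{(H-\lambda+\widetilde W)\psi}\le2|\ip{W\varphi}{\zeta}|-(1-2\epsilon/\gap)\ip{\zeta}{(\lambda-H)\zeta}\le\frac{1.05}{2}\ip{W}{\Sigma W}.
\]
This proves the first claim.

For the second, $e^{t(H-\lambda)}\varphi=\varphi$ implies $e^{t(H-\lambda)}(x,0)\le\varphi(x)/\varphi(0)$. Bound the indicator of $\cN_0$ as before, and apply this inequality to both pieces of the path.
\end{proof}

Let $\xi$ be a centered Gaussian vector in $\ell^2$ with covariance $\Sigma$. If $2\theta\norm{\Sigma}<1$, then $\E e^{\theta\norm{\xi}_2^2}=\det(1-2\theta\Sigma)^{-1/2}<\infty$.

\begin{lem}\label{lem:UI}
If $\delta$ is small, then $\limsup_{T\to\infty}\Q_T[e^{1.02\beta\norm{Y}_2^2/T}]<\infty$.
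\end{lem}

\begin{proof}
We linearize the square with bounded noise, so that Lemma~\ref{lem:laplace} applies. Let $n:=\lceil\epsilon^2T/(2.1\beta)\rceil$, and let $\Lambda$ be a finite box. For $x\in\Lambda$, let the $W(x)$ be independent, each equal to $\epsilon/n$ times a sum of $n$ fair signs. Put $W=0$ elsewhere. Averaging over $W$ gives, for any vector $y$,
\[
\E_We^{\ip{W}{y}}=\prod_{x\in\Lambda}\cosh(\epsilon y_x/n)^n\le e^{1.05\beta\norm{y}_2^2/T}.
\]
On $\cN_0$ we have $\epsilon|Y(x)|/n\le2.1\beta\delta/\epsilon$. Recall that $\log\cosh z\ge z^2/2-z^4/12$. For small $\delta$ and large $T$, independently of $\Lambda$, it follows that on $\cN_0$
\[
\E_We^{\ip{W}{Y}}\ge\exp\Bigl(\frac{1.02\beta}{T}\sum_{x\in\Lambda}Y(x)^2\Bigr).
\]
By Lemma~\ref{lem:laplace} and Fubini's theorem, the $\Q_T$-integral of the right side is at most
\[
C\,\E_W\,\E\,e^{\sqrt{1.05T}\,\ip{W}{\xi}}\le C\,\E\,e^{1.05^2\beta\norm{\xi}_2^2}.
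\]
This is finite because $1.05^2\cdot0.9<1$. Let $\Lambda\uparrow\Z^d$.
\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Proposition~\ref{prop:coll}]
The chain $\widehat X$ has generator $\varphi^{-1}(H-\lambda)\varphi$. Its total jump rate is at most $\mu$, it is reversible for $\varphi^2$, and its spectral gap is at least $\gap$. Let $\widehat\PP$ be its stationary law. The Doob transform gives
\begin{equation}\label{eq:doob}
\Q_T[F]=\widehat\E\Bigl[\frac{F}{\varphi(X_0)\varphi(X_T)};\cN_0\Bigr].
\end{equation}

By the central limit theorem for reversible chains~\cite{KV86}, for each finitely supported $W$ the variable $\ip{W}{Y}/\sqrt T$ converges under $\widehat\PP$ to a centered Gaussian of variance $\ip{W}{\Sigma W}$. The spectral theorem gives $\widehat\E\,Y(x)^2\le T\Sigma_{xx}$. As $\Sigma$ is of trace class, $Y/\sqrt T\to\xi$ in law in $\ell^2$. In particular $\widehat\PP(\cN_0)\to1$ and $\norm{L_T}_2^2\to\norm{\varphi}_4^4$ in probability.

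Removing the first and last $T^{1/4}$ units of time changes $Y$ by at most $4T^{1/4}$ in norm. Since the chain mixes, the three objects $(X_t)_{t\le t_0}$, $Y/\sqrt T$ and $X_T$ are asymptotically independent. Let $F$ be a bounded function of $(X_t)_{t\le t_0}$. By~\eqref{eq:doob} and Lemma~\ref{lem:UI}, for fixed $x$ and $y$,
\[
\Q_T\bigl[e^{\beta\norm{Y}_2^2/T+s\norm{L_T}_2^2}F;X_0=x,X_T=y\bigr]\to
e^{s\norm{\varphi}_4^4}\,\E e^{\beta\norm{\xi}_2^2}\;\varphi(x)\,\widehat\E_x[F]\,\varphi(y).
\]
H\"older's inequality and Lemmas~\ref{lem:laplace} and~\ref{lem:UI} show that the terms with $|x|+|y|$ large have a uniformly small sum, since $\varphi\in\ell^1$. We may thus sum over $x$ and $y$. With~\eqref{eq:tilt}, this proves the limit of the weight and property ii.

The same bounds show that events of vanishing $\widehat\PP$-probability have vanishing weight in~\eqref{eq:tilt}. This gives the first part of property i. For the second part, counting jumps under stationarity yields
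\[
\widehat\PP\Bigl(\max_{t\le T}|X_t|>R\Bigr)\le\sum_{|y|>R}\varphi(y)^2+T\sum_{|y|>R}\sum_{x\sim y}\varphi(x)\varphi(y).
\]
By exponential decay, this tends to zero for $R=C\log T$ with $C$ large.
\end{proof}

\section{Proofs of Main Theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:sharp}}
The bounds on $\beta_c$ were proved in Sections~\ref{sec:free} and~\ref{sec:soliton}. Fix $\beta'\in(\beta_c,\beta_*)$, and take $\delta_1$ from Theorem~\ref{thm:free}. We have
\[
\frac{\E J_T}{T}=2\int_0^T\Bigl(1-\frac tT\Bigr)p_t(0)\,dt .
\]
This tends to $2G(0)$ for $d\ge3$, and it equals $\frac{1}{2\pi}\log T+O(1)$ for $d=2$. In particular $\PP(\cD)\to1$.

Let $\beta<\beta_c$. By Corollary~\ref{cor:sep}, the event $\cD^c$ is negligible. By Theorem~\ref{thm:free}, the variables $e^{\beta\bar J_T/T}\ind_{\cD}$ are uniformly integrable. For $d\ge3$ they converge to one in probability, and hence in $L^1$. For $d=2$ they converge in law to $e^{\beta\gamma}$, jointly with the path. This proves a) and b).

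Lemma~\ref{lem:sep} gives $\limsup T^{-1}\log Z_T(\beta)\le f(\beta)$. For the lower bound, let $\psi$ be a unit vector and use $\norm{L_T}_2^2\ge2\ip{L_T}{\psi^2}-\norm{\psi}_4^4$. By irreducibility, $\E e^{2\beta\ip{\psi^2}{\ell_T}}$ grows at a rate at least the top of the spectrum of $\Delta+2\beta\psi^2$. Hence $\liminf T^{-1}\log Z_T(\beta)\ge\cW_\beta(\psi)$.

Finally let $\beta_c<\beta<\beta_2<\beta'$. Theorem~\ref{thm:free} bounds the weight of $\cD$ by a power of $T$, so
\[
Z_T(\beta)\le T^C+e^{-(\beta_2-\beta)\delta_1T}Z_T(\beta_2).
\]
Since $f(\beta)>0$, this gives $f(\beta_2)\ge(\beta_2-\beta)\delta_1$. Letting $\beta\downarrow\beta_c$ shows that $f'(\beta_c+)\ge\delta_1$. \qed

\subsection{Proof of Theorem~\ref{thm:soliton}}
Existence is Lemma~\ref{lem:compact}, and Lemma~\ref{lem:local} gives $\varphi(0)^2>1/1.14>0.87$. For every unit $\psi$, completing the square gives
\[
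\ip{\psi}{(\lambda-H)\psi}=f(\beta)-\cW_\beta(\psi)+\beta\norm{\psi^2-\varphi^2}_2^2 .
\]
Let $\psi$ be another soliton with its maximum at the origin. Then $\psi/\psi(0)\in\mathcal U$, and Lemma~\ref{lem:stable} gives $\norm{\psi^2-\varphi^2}_2^2\le0.9\norm{\psi^2-\varphi^2}_2^2$. Thus $\psi=\varphi$. Uniqueness implies that $\varphi$ is even.

Outside a finite set we have $\Delta\varphi\ge\lambda\varphi/2$. For small $c$, the function $e^{-c|x|_1}$ satisfies the reverse inequality. The maximum principle gives exponential decay.

Let $\zeta\perp\varphi$. The vector $\zeta-\zeta(0)u$ vanishes at the origin and has norm at least $\norm{\zeta}_2$. By~\eqref{eq:dir} we may take $\gap=0.375\mu$. Then $\Sigma_{xx}\le2\varphi(x)^2/\gap$, so $\Sigma$ is of trace class. Apply Lemma~\ref{lem:stable} to $\psi=(\varphi+\theta\zeta)/\norm{\varphi+\theta\zeta}_2$, and let $\theta\to0$. We get
\[
4\beta\norm{\varphi\zeta}_2^2\le0.9\,\ip{\zeta}{(\lambda-H)\zeta}.
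\]
Now $\Sigma=2SS^*$, where $S$ is $(\lambda-H)^{-1/2}\Pi$ followed by multiplication by $\varphi$. The last inequality says that $4\beta\norm{S}^2\le0.9$, that is, $2\beta\norm{\Sigma}\le0.9$. \qed

\subsection{Proofs of Theorems~\ref{thm:crit} and~\ref{thm:coll}}
Let $\beta_T=\beta_c+s/T$. Choose $\delta_1$ from Theorem~\ref{thm:free} with some $\beta'>\beta_c$, and choose $\delta$ from Proposition~\ref{prop:coll}. Then $\cD\subset\mathcal C_T^c$ and $\cN\subset\mathcal C_T$.

Replacing $\beta_c$ by $\beta_T$ changes the weight by a factor at most $e^{|s|}$. So Corollary~\ref{cor:sep} shows that $(\cD\cup\cN)^c$ has exponentially small weight. By Theorem~\ref{thm:free},
\[
e^{\beta_TJ_T/T}\ind_{\cD}\to e^{2\beta_cG(0)}\qquad\text{in }L^1(\PP).
\]
Proposition~\ref{prop:coll}, with $f(\beta_c)=0$, gives the weight of $\cN$ and the law conditioned on it. Together these prove Theorem~\ref{thm:crit}.

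For $\beta>\beta_c$, take $\delta_1<f(\beta)/\beta$. The weight of $\cD$ is then at most $e^{\beta\delta_1T}=o(e^{Tf(\beta)})$. Corollary~\ref{cor:sep} and Proposition~\ref{prop:coll}, with $s=0$, prove Theorem~\ref{thm:coll}. \qed

\section{Discussion and Further Questions}\label{sec:disc}

\subsection{The planar critical point}
Lemma~\ref{lem:start} uses transience, and we have no substitute for it when $d=2$. We expect the planar soliton at $\beta_c$ to be unique and nondegenerate. In that case the collapsed weight would stay bounded, while Theorem~\ref{thm:free} shows that the diffusive weight has order $T^{\beta_c/2\pi}$. The critical planar walk would then be diffusive, and coexistence would occur near
\[
\beta_c+\frac{\beta_c}{2\pi\norm{\varphi}_4^4}\cdot\frac{\log T}{T}.
\]

\subsection{Other attractions}
For a general finite-range attraction, or in discrete time, the maximizer need not sit on one site. It would be interesting to know whether it can be degenerate at the threshold. The collapsed phase could then dominate at the critical point.

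\subsection{The Schr\"odinger ground state}
Theorem~\ref{thm:soliton} gives uniqueness of the cubic DNLS ground state on $\Z^d$, $d\ge3$, at every mass at or above the excitation threshold. We do not know for which other powers this remains true.

\begin{thebibliography}{99}

\bibitem{A09} A. Asselah, \emph{Large deviation principle for self-intersection local times for random walk in $\Z^d$ with $d\ge5$}, ALEA \textbf{6} (2009), 281--322.

\bibitem{BC04} R. F. Bass and X. Chen, \emph{Self-intersection local time: critical exponent, large deviations, and laws of the iterated logarithm}, Ann. Probab. \textbf{32} (2004), 3221--3247.

\bibitem{BCR06} R. F. Bass, X. Chen, and J. Rosen, \emph{Moderate deviations and laws of the iterated logarithm for the renormalized self-intersection local times of planar random walks}, Electron. J. Probab. \textbf{11} (2006), 993--1030.

\bibitem{Be75} W. Beckner, \emph{Inequalities in Fourier analysis}, Ann. of Math. \textbf{102} (1975), 159--182.

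\bibitem{B02} E. Bolthausen, \emph{Large deviations and interacting random walks}, Saint-Flour 1999, Lecture Notes in Math. 1781, Springer, 2002.

\bibitem{BDT95} E. Bolthausen, J.-D. Deuschel, and Y. Tamura, \emph{Laplace approximations for large deviations of nonreversible Markov processes. The nondegenerate case}, Ann. Probab. \textbf{23} (1995), 236--267.

\bibitem{BKM17} E. Bolthausen, W. K\"onig, and C. Mukherjee, \emph{Mean-field interaction of Brownian occupation measures II: a rigorous construction of the Pekar process}, Comm. Pure Appl. Math. \textbf{70} (2017), 1598--1629.

\bibitem{BoS97} E. Bolthausen and U. Schmock, \emph{On self-attracting $d$-dimensional random walks}, Ann. Probab. \textbf{25} (1997), 531--572.

\bibitem{BL83} H. Brezis and E. Lieb, \emph{A relation between pointwise convergence of functions and convergence of functionals}, Proc. Amer. Math. Soc. \textbf{88} (1983), 486--490.

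\bibitem{BrS95} D. C. Brydges and G. Slade, \emph{The diffusive phase of a model of self-interacting walks}, Probab. Theory Related Fields \textbf{103} (1995), 285--315.

\bibitem{Ca10} F. Castell, \emph{Large deviations for intersection local times in critical dimension}, Ann. Probab. \textbf{38} (2010), 927--953.

\bibitem{Ch14} S. Chatterjee, \emph{Invariant measures and the soliton resolution conjecture}, Comm. Pure Appl. Math. \textbf{67} (2014), 1737--1842.

\bibitem{C10} X. Chen, \emph{Random walk intersections: large deviations and related topics}, Math. Surveys Monogr. 157, Amer. Math. Soc., 2010.

\bibitem{DKK22} P. S. Dey, K. Kirkpatrick, and K. Krishnan, \emph{Phase transition for discrete nonlinear Schr\"odinger equation in three and higher dimensions}, arXiv:2212.00276 (2022).

\bibitem{DV83} M. D. Donsker and S. R. S. Varadhan, \emph{Asymptotics for the polaron}, Comm. Pure Appl. Math. \textbf{36} (1983), 505--528.

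\bibitem{EN78} R. S. Ellis and C. M. Newman, \emph{Limit theorems for sums of dependent random variables occurring in statistical mechanics}, Z. Wahrsch. Verw. Gebiete \textbf{44} (1978), 117--139.

\bibitem{HKW11} Y. Hu, D. Khoshnevisan, and M. Wouts, \emph{Charged polymers in the attractive regime: a first-order transition from Brownian scaling to four-point localization}, J. Stat. Phys. \textbf{144} (2011), 948--977.

\bibitem{KV86} C. Kipnis and S. R. S. Varadhan, \emph{Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. \textbf{104} (1986), 1--19.

\bibitem{LG94} J.-F. Le Gall, \emph{Exponential moments for the renormalized self-intersection local time of planar Brownian motion}, S\'eminaire de Probabilit\'es XXVIII, Lecture Notes in Math. 1583, Springer, 1994, 172--180.

\bibitem{MA94} R. S. MacKay and S. Aubry, \emph{Proof of existence of breathers for time-reversible or Hamiltonian networks of weakly coupled oscillators}, Nonlinearity \textbf{7} (1994), 1623--1643.

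\bibitem{Mo56} E. W. Montroll, \emph{Random walks in multidimensional spaces, especially on periodic lattices}, J. Soc. Indust. Appl. Math. \textbf{4} (1956), 241--260.

\bibitem{MV16} C. Mukherjee and S. R. S. Varadhan, \emph{Brownian occupation measures, compactness and large deviations}, Ann. Probab. \textbf{44} (2016), 3934--3964.

\bibitem{SS26} T. Schmidt and M. Sellke, \emph{On anti-confinement estimates for self-repelling random walks}, arXiv:2602.14497 (2026).

\bibitem{V69} S. R. S. Varadhan, Appendix to K. Symanzik, \emph{Euclidean quantum field theory}, in Local Quantum Theory (R. Jost, ed.), Academic Press, 1969.

\bibitem{Wa39} G. N. Watson, \emph{Three triple integrals}, Quart. J. Math. Oxford Ser. \textbf{10} (1939), 266--276.

\bibitem{W99} M. I. Weinstein, \emph{Excitation thresholds for nonlinear localized modes on lattices}, Nonlinearity \textbf{12} (1999), 673--691.

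\end{thebibliography}
\end{document}
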